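\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{qu}[subsubsection]{Question}

\newcommand{\mk}{\Bbbk}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mF}{\mathbb{F}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
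\newcommand{\SG}{\mathsf{S}}
\newcommand{\CG}{\mathsf{C}}
\newcommand{\NG}{\mathsf{N}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Fr}{\mathtt{Fr}}
\newcommand{\Fen}{\mathtt{Fr}^{\mathrm{en}}}
\newcommand{\Fin}{\mathtt{Fr}_{\mathrm{in}}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\Triv}{\mathrm{Triv}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\hH}{\widehat{\mathrm{H}}}

\title[Locally semisimple tensor categories]{Locally semisimple tensor categories of arbitrary growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study locally semisimple (Frobenius exact) pretannakian categories in characteristic $p>2$, with no hypothesis on growth. We prove that the Frobenius functor decomposes every object into objects of the Verlinde category and `pure' objects, which have $2p-2$ possible types. Two of these are the types of even and odd vector spaces. We show that the other $2p-4$ types also exist, by constructing new tensor categories as hearts of perverse t-structures on a limit of derived categories of general linear groups.
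\end{abstract}

\maketitle

\section*{Introduction}

Let $\mk$ be a field of characteristic $p>2$. Tensor categories are $\mk$-linear, abelian, rigid and symmetric, with $\End(\unit)=\mk$. Such a category is pretannakian if its objects have finite length, and of moderate growth if moreover the length of $X^{\otimes n}$ is bounded by an exponential in $n$ for each object $X$. A statement holds \emph{locally} if it holds after extension of scalars to some non-zero commutative ind-algebra.

Deligne's theory in characteristic zero \cite{De1,De2} rests on two local facts, neither of which needs a growth hypothesis. Every short exact sequence splits locally, and every non-zero object locally has an even or an odd line as a direct summand. In characteristic $p$ the first can fail. Coulembier \cite{Co} called a tensor category \emph{locally semisimple} when it holds, proved that this is equivalent to exactness of a Frobenius twist, and used Frobenius twists to characterise tannakian categories. The same categories are called Frobenius exact in \cite{EO1}. In moderate growth, the second fact is repaired by admitting all simple objects of the Verlinde category $\Ver_p$.

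\begin{thmA}[Coulembier--Etingof--Ostrik \cite{CEO}]\label{ThmA}
A pretannakian category over an algebraically closed field of characteristic $p$ has a tensor functor to $\Ver_p$ if and only if it is locally semisimple and of moderate growth.
\end{thmA}

Recent work \cite{CF,OA} on the conjecture in \cite{BEO} drops local semisimplicity for finite categories, and so remains within moderate growth. Here we keep local semisimplicity and drop the growth hypothesis. There is then no fibre functor to $\Ver_p$, as the interpolation categories in \cite{EHO} show. One could still expect the local theory to be that of $\Ver_p$. We prove that it is not, and we determine which new possibilities arise.

For a non-projective indecomposable $\mk\SG_p$-module $M$ and an object $X$, let $\Fr_M(X)$ be the image of the canonical morphism from the $\SG_p$-invariants to the $\SG_p$-coinvariants of $M^\ast\otimes X^{\otimes p}$. It is the `multiplicity object' of $M$ in $X^{\otimes p}$. The Heller shifts $\Omega^s\mk$ of the trivial module are indexed by $s\in\mZ/(2p-2)$. We call $X$ {\bf pure of type $s$} if $\Fr_M(X)=0$ for all $M\not\simeq\Omega^s\mk$. Even vector spaces are pure of type $0$ and odd ones are pure of type $p-1$. Let $\bT^\flat\subset\bT$ be the full subcategory of direct sums of pure objects. The following counterpart of Theorem~\ref{ThmA} is proved in Theorem~\ref{ThmPure} and Proposition~\ref{PropZero}.

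\begin{thmA}\label{ThmB}
Let $\bT$ be a locally semisimple pretannakian category over $\mk=\overline{\mk}$.
\begin{enumerate}[(i)]
\item Every object $\Fr_M(X)$ is pure. The Frobenius functor is thus a Frobenius-linear tensor functor $\bT\to\bT^\flat\boxtimes\Ver_p$, where $\bT^\flat$ is a tensor subcategory graded by the types.
\item If $X$ is pure of type $0$ and $\Lambda^dX\neq0$, then $\unit^{\oplus d}$ is locally a direct summand of $X$.
\end{enumerate}
\end{thmA}

So objects of type $0$ behave locally as vector spaces of finite or infinite dimension. By Theorem~\ref{ThmA}, only the types $0$ and $p-1$ occur in moderate growth. Our main result, proved in Theorem~\ref{ThmExist}, is that in general no type can be omitted.

\begin{thmA}\label{ThmC}
For every $s\in\mZ/(2p-2)$ there is a locally semisimple pretannakian category over $\mk$ which contains a non-zero pure object of type $s$.
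\end{thmA}

Some consequences are derived in Section~\ref{SecCons}. We write $\Fr_+=\Fr_{\mk}$ and $\Fr_-=\Fr_{\mathrm{sgn}}$, and $\Fin$ for the analogue of $\Fr_+$ for the cyclic group $\CG_p<\SG_p$. Part (iii) answers the three parts of \cite[Question~4.2.7]{Co} for locally semisimple pretannakian categories.

\begin{thmA}\label{ThmD}
Let $\mk=\overline{\mk}$, and let $X\in\bT$ be as in Theorem~\ref{ThmC}, with $s\notin\{0,p-1\}$.
\begin{enumerate}[(i)]
\item No non-zero object of $\Ver_p$ is locally a direct summand of $X$ in $\bT\boxtimes\Ver_p$.
\item There is no tensor functor from $\bT$ to an ultraproduct of locally semisimple categories of moderate growth.
\item There are locally semisimple pretannakian categories in which $\Fin\not\simeq\Fr_+\oplus\Fr_-$ if $p>3$, and in which $\Fin$ is not monoidal if $p=3$. On the other hand, $\Fr_+\circ\Fr_-=0=\Fr_-\circ\Fr_+$ holds in all such categories.
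\end{enumerate}
\end{thmA}

The categories in Theorem~\ref{ThmC} all lie in one triangulated category, a limit of the $D^b(\Rep\,\GL_N)$. We change its t-structure so that the vector representation $V$ stays in the heart, while its Frobenius twist $V^{(1)}$ is replaced by $V^{(1)}[s]$. The tensor product turns out to remain exact. The change is made by tensoring with complexes of permutation modules for the symmetric groups, which generalise the twist by the sign character.

Several ingredients are borrowed. Ultraproducts of general linear groups appear in \cite{EHO}, and filtrations of mixed tensors are used to construct abelian tensor categories in \cite{EHS}. Our twisting complexes are relative syzygies in the sense of Alperin \cite{Al}; see Miller \cite{Mi} for related invertible complexes. The Ext computation relies on \cite{FFSS}, and the treatment of Tate cohomology in Section~\ref{SecTate} follows Kaledin \cite{Ka}. Iteration of Frobenius functors, which we use for Theorem~\ref{ThmB}, is also central in \cite{Co,CEO}.

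Section~\ref{SecPrel} collects background and Section~\ref{SecPure} proves Theorem~\ref{ThmB}. In Section~\ref{SecCoh} we compute the stable cohomology which controls the construction. The new categories are defined in Section~\ref{SecNew}, and in Section~\ref{SecFrob} we show that they are locally semisimple.

\section{Preliminaries and notation}\label{SecPrel}

Complexes are graded cohomologically. For an object $U$ with an action of a finite group $H$, we write $U^H$ and $U_H$ for the invariants and coinvariants. Statements in \cite{Co} are numbered as in its latest arXiv version.

\subsection{Tensor categories}

\subsubsection{}\label{Triv} Let $\Triv_H(U)$ be the image of $U^H\to U_H$. This construction commutes with exact functors. For a $\mk H$-module it gives the maximal trivial direct summand. It vanishes on objects induced from subgroups of index divisible by $p$, and it does not change if $H$ is replaced by a subgroup containing the normaliser of a Sylow $p$-subgroup. See \cite[Corollary~2.2.3 and Proposition~2.2.8]{Co}.

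\subsubsection{}\label{LSS} By \cite[Theorems~3.2.2 and 3.2.4]{Co}, each of the following conditions is equivalent to local semisimplicity of a tensor category $\bT$.
\begin{enumerate}[(a)]
\item There is a non-zero commutative ind-algebra $\cA$ such that $\cA\otimes-$ sends all short exact sequences in $\bT$ to split sequences of $\cA$-modules.
\item For each non-zero $\alpha:\unit\to Z$, the induced morphism $\alpha^p:\unit\to\Sym^pZ$ is non-zero.
\end{enumerate}
For any non-zero commutative $\cA$, the functor $\cA\otimes-$ is exact, faithful and symmetric monoidal.

\subsection{Frobenius functors}

\subsubsection{}\label{Sp} Let $\NG=\mF_p\rtimes\mF_p^\times$ be the normaliser of $\CG_p$ in $\SG_p$. Green correspondence identifies the non-projective indecomposable modules of $\SG_p$ and of $\NG$, all of which are defined over $\mF_p$. By \ref{Triv}, either group can be used to compute $\Fr_M(X)=\Triv(M^\ast\otimes X^{\otimes p})$.

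These modules are the simple objects of the semisimplification $\bV$ of $\Rep\,\SG_p$. Each is uniquely of the form $\Omega^gL$, with $g\in\mZ/(2p-2)$ and $L$ a simple object of a subcategory $\Ver_p^+\subset\bV$, see \cite[\S4]{EO2}. The invertible ones are the $\Omega^g\mk$. For $g$ even they are the $p-1$ characters of $\NG$, with $\Omega^{p-1}\mk=\mathrm{sgn}$. For $g$ odd they are the $\NG$-modules of dimension $p-1$, and they are odd lines in $\bV$.

We denote by $J_j$ the indecomposable $\mk\CG_p$-module of dimension $j<p$, and also its image in $\Ver_p$. The category $\Ver_p^+$ is spanned by the $J_j$ with $j$ odd.

\subsubsection{}\label{Frob} For pretannakian $\bT$ over $\mk=\overline{\mk}$, we have additive Frobenius-linear symmetric monoidal functors
$$\Fen:\bT\to\bT\boxtimes\bV,\;\; X\mapsto\bigoplus_M\Fr_M(X)\boxtimes M,\qquad \Fr:\bT\to\bT\boxtimes\Ver_p,\;\; X\mapsto\bigoplus_j\Fr_j(X)\boxtimes J_j.$$
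Here $\Fr_j(X)=\Triv_{\CG_p}(J_j^\ast\otimes X^{\otimes p})$ is the sum of the $\Fr_M(X)$ over the $\NG$-modules $M$ of dimension $j$, and $\Fr_1=\Fin$. Both functors are exact and faithful if $\bT$ is locally semisimple. We refer to \cite[\S4]{Co}, \cite{EO1} and \cite[\S3]{CEO}. The functors $\Fr_M$ and $\Fr_j$ commute with all exact symmetric monoidal functors, including Frobenius-linear ones. In $\Ver_p$ itself we have, by \cite[\S3]{Os},
\begin{equation}\label{eqOs}
\Fr(J_j)=\unit\boxtimes J_j\quad\mbox{for $j$ odd},\qquad \Fr(J_j)=J_{p-1}\boxtimes J_{p-j}\quad\mbox{for $j$ even}.
\end{equation}

\subsection{Permutation modules}

\subsubsection{} A $p$-permutation module is a direct summand of a permutation module. For a $p$-subgroup $Q<H$, the Brauer quotient $U[Q]$ is the quotient of $U^Q$ by the images of the transfers from proper subgroups of $Q$. On $p$-permutation modules it commutes with tensor products and duals, and it sends the module with basis an $H$-set $I$ to the one with basis $I^Q$. Moreover $U[R][Q]=U[RQ]$ if $Q$ normalises $R$. See \cite{Br}. We apply it to complexes termwise. The next lemma is due to Bouc \cite{Bo}.

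\begin{lemma}\label{LemBouc}
Let $Y$ be a bounded complex of $p$-permutation $\mk H$-modules. If every $Y[Q]$ has cohomology only in degree $d$, then $Y$ is homotopy equivalent to a module placed in degree $d$. In particular, $Y^H$ and $Y_H$ have cohomology only in degree $d$.
\end{lemma}
\begin{proof}
Let $f$ be a morphism of $p$-permutation modules with all $f[Q]$ surjective. By induction on $|Q|$, it is surjective on $Q$-invariants for all $p$-subgroups $Q$. Its target is a summand of a sum of modules $\mk[H/Q]$, so $f$ splits. We can therefore remove the highest term of $Y$ as long as its degree exceeds $d$. Dually, we can remove the terms below degree $d$.
\end{proof}

\subsection{Polynomial functors}\label{SecPol}

\subsubsection{} Let $H=\SG_{n_1}\times\cdots\times\SG_{n_r}$. Let $\cY$ be the category of summands of direct sums of modules $\mk[H/H']$, with $H'$ a product of Young subgroups. It is closed under tensor products and duals. Let $\cP$ be the category of strict polynomial functors of multidegree $(n_1,\ldots,n_r)$ in variables $A_1,\ldots,A_r$, see \cite{FS}. It is the category of polynomial representations of $\prod\GL(A_i)$ of that multidegree whenever $\dim A_i\ge n_i$, and it has finite global dimension. For $r=2$ we write $\cY_{a,b}$ and $\cP_{a,b}$.

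The group $H$ acts on $\sT=\bigotimes_iA_i^{\otimes n_i}$. For $Y\in\cY$ we set
$$\Gamma_Y=(Y\otimes\sT)^H,\qquad S_Y=(Y\otimes\sT)_H,\qquad \Phi\langle Y\rangle=\Hom_{\cP}(\Gamma_{Y^\ast},\Phi)\quad\mbox{for }\Phi\in\cP.$$
If $Y=\mk[H/H']$, then $\Gamma_Y$ and $S_Y$ are tensor products of divided and of symmetric powers, and $\Phi\langle Y\rangle$ is a weight space of $\Phi$. Hence the $\Gamma_Y$ are the projective objects of $\cP$ and the $S_Y$ are the injective ones.

\subsubsection{}\label{Principle} The functor $\Phi\mapsto\Phi\langle Y\rangle$ is exact and sends $\sT$, with its $H$-action, to $Y$. So if $\Phi$ is obtained from $\sT$ by tensoring with modules and taking invariants, coinvariants or Brauer quotients, then $\Phi\langle Y\rangle$ is obtained from $Y$ in the same way, naturally in $Y$. In particular,
\begin{equation}\label{eqHom}
\Hom_{\cP}(\Gamma_Y,\Gamma_{Y'})=(Y^\ast\otimes Y')^H,\qquad \Hom_{\cP}(\Gamma_Y,S_{Y'})=(Y^\ast\otimes Y')_H.
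\end{equation}
We extend this notation termwise to complexes. By \eqref{eqHom}, $Y\mapsto\Gamma_Y$ is an equivalence $K^b(\cY)\to D^b(\cP)$, and $\Hom(-,S_Y)\simeq\Hom(\Gamma_Y,-)^\ast$ on $D^b(\cP)$.

\section{Pure objects}\label{SecPure}

In this section $\mk$ is algebraically closed, $\bT$ is locally semisimple and pretannakian, and $\cA$ is as in \ref{LSS}(a). By \ref{Frob}, the pure objects of type $s$ form a Serre subcategory $\bT_s$, with $\bT_s\otimes\bT_{s'}\subset\bT_{s+s'}$ and $\bT_s^\ast=\bT_{-s}$. A non-zero object has at most one type. Thus $\bT^\flat=\bigoplus_s\bT_s$ is a graded tensor subcategory.

\subsection{Iterating the Frobenius functor}

\begin{lemma}\label{LemJordan}
For an object $U\in\bT$ with an action of $\NG$, there is an $\NG$-equivariant isomorphism of $\cA$-modules
$$\cA\otimes U\;\simeq\;\bigoplus_M(\cA\otimes U_M)\otimes M,$$
where $M$ runs over the indecomposable $\mk\NG$-modules and $\NG$ acts trivially on $U_M\in\bT$. For non-projective $M$ we may take $U_M=\Triv_{\NG}(M^\ast\otimes U)$.
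\end{lemma}
\begin{proof}
The radical of $\mk\CG_p$ is generated by an eigenvector $x$ of $\mF_p^\times$. An action of $\NG$ is therefore a $\mZ/(p-1)$-grading together with a homogeneous endomorphism $x$ such that $x^p=0$. Put $K_i=\ker x^i$ and $U_i=K_i/(K_{i-1}+xK_{i+1})$. Choose graded sections of $\cA\otimes K_i\to\cA\otimes U_i$. They induce a morphism
$$\bigoplus_{i=1}^p(\cA\otimes U_i)\otimes\mk[x]/x^i\;\to\;\cA\otimes U.$$
It is an isomorphism on the graded pieces of the filtration by the $\ker x^i$, as in the proof of the Jordan normal form. Decomposing the $U_i$ by degree gives the first claim. For the second, apply $\Triv_{\NG}(M^\ast\otimes-)$ and \cite[Lemma~2.3.1]{Co}.
\end{proof}

\subsubsection{} Let $\Sigma$ be the set of pairs $(M,M')$ of simple objects of $\bV$ such that $\Fr_{M'}\Fr_M(X)\ne0$ for some $X\in\bT$. Since $\Fen$ is monoidal and tensor products of non-zero objects are non-zero, $\Sigma$ is closed under taking simple summands of tensor products in $\bV\boxtimes\bV$.

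\begin{lemma}\label{LemInv}
If $(M,M')\in\Sigma$, then $M'$ is invertible.
\end{lemma}
\begin{proof}
The functor $\Fr$ is exact and symmetric monoidal, so $\Fr(\Fr_jX)\simeq\Fr_j(\Fr X)$ in $\bT\boxtimes\Ver_p$. By \eqref{eqOs} and monoidality, $\Fr_j$ maps all of $\bT\boxtimes\Ver_p$ into the subcategory of sums of objects $Y\boxtimes J_1$ and $Y\boxtimes J_{p-1}$. Hence $\Fr_i\Fr_j=0$ on $\bT$ unless $i\in\{1,p-1\}$.
\end{proof}

\begin{lemma}\label{LemDet}
If $(\chi,\chi')\in\Sigma$ for characters $\chi,\chi'$ of $\NG$, then $\chi=\chi'$.
\end{lemma}
\begin{proof}
Index the factors of $X^{\otimes p^2}$ by $\mF_p^2$, divided into blocks $\mF_p\times\{y\}$. Let $E=E_1\times E_2$ be the group of translations, where $E_1$ preserves each block and $E_2$ permutes them. The group $\GL_2(\mF_p)$ normalises $E$ and so acts on $\Triv_E(X^{\otimes p^2})$. Both $E$ and the group $B$ of upper triangular matrices lie in $\NG\wr\NG$.

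Apply Lemma~\ref{LemJordan} to $X^{\otimes p}$ and write $X_M=(X^{\otimes p})_M$. Expand the $p$-th tensor power of the resulting direct sum, and apply the lemma again to each $X_M^{\otimes p}$. This gives an $\NG\wr\NG$-equivariant decomposition
$$\cA\otimes X^{\otimes p^2}\;\simeq\; R\,\oplus\,\bigoplus_{M,M'}(\cA\otimes X_{M,M'})\otimes(M^{\otimes p}\otimes M').$$
Here $X_{M,M'}=\Fr_{M'}\Fr_M(X)$ if $M$ and $M'$ are non-projective, and $R$ is the sum of the mixed terms. As $E_2$ permutes these freely, $\Triv_E(R)=0$.

Suppose that $X_{M,M'}\ne0$ and that $M^{\otimes p}\otimes M'$ has a trivial $E$-summand. Neither $M$ nor $M'$ is projective, since otherwise $E_1$ or $E_2$ would act freely. Let $j=\dim M$ and $i=\dim M'$. Semisimplifying with respect to $E_1$ and then $E_2$ shows that $\Fr(J_j)\otimes(\unit\boxtimes J_i)$ contains the unit. By \eqref{eqOs}, $j$ is odd and $i=j$. Lemma~\ref{LemInv} then forces $i=j=1$. We obtain a $B$-equivariant isomorphism
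$$\cA\otimes\Triv_E(X^{\otimes p^2})\;\simeq\;\bigoplus_{\chi,\chi'}(\cA\otimes X_{\chi,\chi'})\otimes(\chi^{\otimes p}\otimes\chi'),$$
with $\chi,\chi'$ running over characters. The unipotent radical of $B$ acts trivially on the right-hand side. Its conjugates generate $\mathsf{SL}_2(\mF_p)$, which therefore acts trivially on $\Triv_E(X^{\otimes p^2})$. But $\mathrm{diag}(a,a^{-1})$ acts on $\chi^{\otimes p}\otimes\chi'$ by $\chi(a)\chi'(a)^{-1}$.
\end{proof}

\begin{thm}\label{ThmPure}
For $M=\Omega^gL$ as in \ref{Sp} and $X\in\bT$, the object $\Fr_M(X)$ is pure of type $pg$.
\end{thm}
\begin{proof}
Let $\Sigma_0$ be the set of $(g,h)$ with $(\Omega^g\mk,\Omega^h\mk)\in\Sigma$. It is a subgroup of $(\mZ/(2p-2))^2$. By Lemma~\ref{LemInv}, every element of $\Sigma$ has the form $(\Omega^gL,\Omega^h\mk)$. The fusion rules of $\Ver_p^+$ show that $L^{\otimes n}$ contains the unit for all large $n$. Taking $n\equiv1$ modulo $2p-2$, we find $(g,h)\in\Sigma_0$.

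By Lemma~\ref{LemDet}, if $(g,h)\in\Sigma_0$ and $g,h$ are even, then $g=h$. For any $(g,h)\in\Sigma_0$ we thus have $2g=2h$, so $h\in\{g,g+p-1\}$ has the parity of $g$. In particular $g=0$ implies $h=0$. Hence $\Sigma_0$ is the graph of a function $\theta$, and each non-zero $\Fr_{\Omega^gL}(X)$ is pure of type $\theta(g)$. For even $g$ we have $\theta(g)=g=pg$.

For odd $g$ we have $pg=g+p-1$, so we must exclude $\theta(g)=g$. In that case there is a non-zero pure object $Y$ of type $g$, and $\Fen(Y)=Y'\boxtimes\Omega^g\mk$ with $Y'$ again pure of type $g$. The odd line $\Omega^g\mk\in\bV$ is pure of type $p-1$, so $\Fen(Y)$ has type $g+p-1$. This is impossible, because the exact faithful symmetric monoidal functor $\Fen$ preserves types.
\end{proof}

\subsection{Objects of type zero}
As in \cite{Co}, $\Lambda^dX$ is the image of the antisymmetriser on $X^{\otimes d}$, and $\Fr_+^{(j)}X=\Triv_{\SG_{p^j}}(X^{\otimes p^j})$.

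\begin{prop}\label{PropZero}
If $X\in\bT_0$ and $\Lambda^dX\ne0$, then $\unit^{\oplus d}$ is locally a direct summand of $X$.
\end{prop}
\begin{proof}
By \cite[Proposition~5.1.8]{Co}, the conclusion is equivalent to $\Lambda^d\Fr_+^{(j)}X\ne0$ for all $j$. By Theorem~\ref{ThmPure}, $\Fr_+$ restricts to an exact faithful symmetric monoidal endofunctor of $\bT_0$. So $\Lambda^d\Fr_+^jX\ne0$ for the iterates $\Fr_+^j$, and it suffices to prove $\cA\otimes\Fr_+^{(j)}X\simeq\cA\otimes\Fr_+^jX$.

Let $W_j<\SG_{p^j}$ be the $j$-fold wreath product of $\NG$. It contains the normaliser of a Sylow subgroup, see the proof of \cite[Lemma~1.1.3]{Co}. By \ref{Triv}, it is enough to show the following: $\cA\otimes X^{\otimes p^j}$ is the direct sum of $\cA\otimes\Fr_+^jX$, with trivial $W_j$-action, and of objects induced from subgroups of $W_j$ of index divisible by $p$.

We use induction on $j$, and expand the $p$-th power of such a sum. The mixed terms are permuted freely by $\CG_p$, and the $p$-th power of an object induced from $H$ is induced from $H\wr\NG$. These terms have the required form. By Lemma~\ref{LemJordan}, the remaining term $\cA\otimes(\Fr_+^jX)^{\otimes p}$ is the sum of $\cA\otimes\Fr_+^{j+1}X$ and of terms with $M$ projective. Such $M$ are induced from $\mF_p^\times<\NG$.
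\end{proof}

\section{Stable cohomology of general linear groups}\label{SecCoh}

From now until Theorem~\ref{ThmExist} we take $\mk=\mF_p$, and we fix $s\in\mZ$.

\subsection{Twisting complexes}

\subsubsection{} For a $p$-group $Q$ acting on a finite set $I$, consider the integer
$$w(Q,I)=\frac{|I|-|I/Q|}{p-1}.$$
It is additive for disjoint unions of $Q$-sets. We write $w(Q,n)$ if $Q$ acts on $n$ points through a given homomorphism to $\SG_n$. If $\CG_p^n\rtimes Q$ acts on $n$ blocks of size $p$, then
\begin{equation}\label{eqw}
w(\CG_p^n\rtimes Q,pn)=n+w(Q,n).
\end{equation}

\begin{lemma}\label{LemTheta}
For each $n$ there is a complex $\Theta_n\in K^b(\cY)$ for $\SG_n$, of Euler characteristic prime to $p$, such that each $\Theta_n[Q]$ has cohomology only in degree $-s\,w(Q,n)$. We can arrange that $\Theta_0=\Theta_1=\mk$, and that $\Theta_p$ is a non-zero sum of copies of $\mk[s]$ in the stable module category of $\SG_p$.
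\end{lemma}
\begin{proof}
For a partition $\lambda$ of $n$, let $D_\lambda$ be the augmentation $\mk[\SG_n/\SG_\lambda]^{\oplus p}\to\mk$, placed in degrees $-1$ and $0$. Its Euler characteristic is $1$ modulo $p$. The complex $D_\lambda[Q]$ has cohomology only in degree $-1$ if the partition $\mu$ given by the orbits of $Q$ refines $\lambda$, and only in degree $0$ otherwise.

By triangularity, the indicator functions of the sets $\{\mu\,|\,\mu\mbox{ refines }\lambda\}$ form a basis of the $\mZ$-valued functions on partitions of $n$. Since $s\,w(Q,n)$ depends only on $\mu$, it is a combination of these with integer coefficients $c_\lambda$. Put $\Theta_n=\bigotimes_\lambda D_\lambda^{\otimes c_\lambda}$, where negative powers are powers of the dual. For $n\le1$ we take the empty product.

For $n=p$ we have $c_{(p)}=s$. In the stable category, $D_{(p)}$ is a sum of $p-1$ copies of $\mk[1]$ and every other $D_\lambda$ is $\mk$.
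\end{proof}

\subsubsection{}\label{Yab} Let $M_{a,b}$ be the sum of the modules $\mk[\SG_a/\SG_\lambda]\boxtimes\mk[\SG_b/\SG_\mu]$ over all partitions $\lambda,\mu$. We define
$$Y_{a,b}=(\Theta_a\boxtimes\Theta_b^\ast)\otimes M_{a,b}\;\in\;K^b(\cY_{a,b}).$$
For $Q<\SG_a\times\SG_b$, the cohomology of $Y_{a,b}[Q]$ lies in degree
\begin{equation}\label{eqdeg}
-s\,\bigl(w(Q,a)-w(Q,b)\bigr).
\end{equation}
For $Y\in K^b(\cY_{a,b})$, we write $Y^\dagger$ for $Y^\ast$ regarded in $K^b(\cY_{b,a})$. Then $Y_{a,b}^\dagger\simeq Y_{b,a}$.

\subsection{Traceless tensors}

\subsubsection{}\label{Koszul} Let $G=\GL_N$, with vector representation $V$. For finite dimensional vector spaces $A,B$ we define $G$-algebras
$$\bS(A,B)=\Sym(A\otimes V\oplus B\otimes V^\ast),\qquad \bN(A,B)=\bS(A,B)/(A\otimes B),$$
where $A\otimes B$ is embedded by the coevaluation $\mk\to V\otimes V^\ast$.

Put $\alpha=\dim A$ and $\beta=\dim B$. If $N\ge\alpha+\beta$, a basis of $A\otimes B$ is a regular sequence. Indeed, the part of its zero set where $A\to V^\ast$ has rank $r$ has codimension $(\alpha-r)(N-r)+r\beta\ge\alpha\beta$. So the Koszul complex $\Lambda^\bullet(A\otimes B)\otimes\bS(A,B)$ resolves $\bN(A,B)$.

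For $Y\in\cY_{a,b}$, we apply $\langle Y\rangle$ to the parts of bidegree $(a,b)$ in $(A,B)$. Then $\bS\langle Y\rangle$ is the value of $S_Y$ at $(V,V^\ast)$. We denote this $G$-module again by $S_Y$, and similarly for $\Gamma_Y$. Define
$$\nabla_Y=\bN\langle Y\rangle,\qquad \Delta_Y=(\nabla_{Y^\dagger})^\ast.$$
There are natural maps $S_Y\to\nabla_Y$ and $\Delta_Y\to\Gamma_Y$. For the complexes $Y=Y_{a,b}$ we write $\nabla_{a,b}$ and $\Delta_{a,b}$, so that $\Delta_{a,b}^\ast\simeq\nabla_{b,a}$.

A superscript $(1)$ on a $G$-module denotes pullback along the Frobenius endomorphism of $G$. Thus $\bS(A,B)^{(1)}=\Sym(A\otimes V^{(1)}\oplus B\otimes V^{\ast(1)})$. Let $\cE$ be the graded space with one-dimensional components in degrees $0,2,\ldots,2p-2$, and $\cE_+$ its part of positive degree.

\begin{prop}\label{PropCoh}
Fix the vector spaces below, and a multidegree. For large $N$ we have in that multidegree, equivariantly for the general linear groups of these spaces,
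\begin{align*}
\HH^\ast\Bigl(G,\bigotimes_{i=1}^3\bN(A_i,B_i)\Bigr)&\simeq\Sym\Bigl(\bigoplus_{i\ne j}A_i\otimes B_j\Bigr),\quad\mbox{placed in degree $0$},\\
\HH^\ast\bigl(G,\bN(A,B)^{(1)}\otimes\bN(A',B')\bigr)&\simeq\Sym\bigl(\cE_+\otimes A\otimes B\,\oplus\, A\otimes B'^{(1)}\,\oplus\, A'^{(1)}\otimes B\bigr).
\end{align*}
\end{prop}
\begin{proof}
For large $N$, extensions between polynomial representations agree with those between strict polynomial functors, and $\HH^\ast(G,V^{(1)}\otimes V^{\ast(1)})=\cE$, see \cite{FS}. Together with the coevaluations and the $p$-th power maps, this yields an equivariant algebra morphism
\begin{equation}\label{eqFFSS}
\Sym\bigl(\cE\otimes A\otimes B\oplus A\otimes B'^{(1)}\oplus A'^{(1)}\otimes B\oplus A'\otimes B'\bigr)\to\HH^\ast\bigl(G,\bS(A,B)^{(1)}\otimes\bS(A',B')\bigr).
\end{equation}
We claim that it is bijective in the given multidegree.

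After choosing bases, the target is $\Ext^\ast(\bigotimes_iC_i,\bigotimes_jD_j)$. Here each $C_i$ is the divided power functor $\Gamma^\bullet$ or its Frobenius twist, and each $D_j$ is $\Sym^\bullet$ or its twist. These functors are exponential, so multiplication identifies the target with $\bigotimes_{i,j}\Ext^\ast(C_i,D_j)$, see \cite[Theorem~1.7]{FFSS}. If both functors are twisted, then $\Ext^\ast(C_i,D_j)=\Sym(\cE)$ as an algebra by \cite[Theorem~4.5]{FFSS}. Otherwise $C_i$ is projective or $D_j$ is injective, and $\Ext^\ast(C_i,D_j)$ is a polynomial algebra on one invariant. This proves the claim.

Now resolve each factor $\bN$ by its Koszul complex. By \eqref{eqFFSS}, the first page of the resulting spectral sequence is the Koszul complex of a polynomial algebra on some of its generators. For the second formula these span $\cE^0\otimes A\otimes B\oplus A'\otimes B'$. For the first, we take $A=B=0$, $A'=\bigoplus A_i$ and $B'=\bigoplus B_i$, and they span $\bigoplus_iA_i\otimes B_i$. In both cases the second page is concentrated in Koszul degree $0$, which gives the result.
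\end{proof}

\begin{cor}\label{CorCoh}
For fixed bidegrees and large $N$, the following hold.
\begin{enumerate}[(i)]
\item Let $Y\in\cY_{a,b}$ and $Y'\in\cY_{a',b'}$. Then $\Ext^i_G(\Delta_Y,\nabla_{Y'})=0$ unless $i=0$ and $(a,b)=(a',b')$. In that case the natural map $\Hom_{\cP}(\Gamma_Y,S_{Y'})\to\Hom_G(\Delta_Y,\nabla_{Y'})$ is bijective.
\item $\HH^i(G,\nabla_{a_1,b_1}\otimes\nabla_{a_2,b_2}\otimes\nabla_{a_3,b_3})=0$ for $i\ne0$.
\item $\HH^i(G,\nabla_{a,b}^{(1)}\otimes\nabla_{a',b'})=0$ for $i<s(a-b)$.
\end{enumerate}
\end{cor}
\begin{proof}
We use \ref{Principle} throughout. For (i), take $A_3=B_3=0$ in Proposition~\ref{PropCoh}. The cohomology of $\nabla_{Y^\dagger}\otimes\nabla_{Y'}$ is $\Sym(A_1\otimes B_2\oplus A_2\otimes B_1)\langle Y^\dagger\boxtimes Y'\rangle$. This vanishes for different bidegrees, and otherwise equals $(Y^\ast\otimes Y')_{\SG_a\times\SG_b}$. Its elements are represented by the contractions which match the tensor factors of $\Gamma_Y$ with those of $S_{Y'}$. These are the morphisms in \eqref{eqHom}.

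For (ii), put $Y=Y_{a_1,b_1}\boxtimes Y_{a_2,b_2}\boxtimes Y_{a_3,b_3}$. The relevant part of $\Sym(\bigoplus_{i\ne j}A_i\otimes B_j)$ is a direct sum of functors $\sT_W$. Here $W=\prod_{i\ne j}\SG_{n_{ij}}$, and $\SG_{n_{ij}}$ permutes $n_{ij}$ pairs of tensor factors $A_i\otimes B_j$. So the cohomology in (ii) is that of the sum of the complexes $Y_W$. For a $p$-subgroup $Q<W$, the factors $A_i$ and the factors $B_j$ form isomorphic $Q$-sets. By \eqref{eqdeg}, the cohomology of $Y[Q]$ lies in degree $0$, and we apply Lemma~\ref{LemBouc}.

For (iii), put $Y=Y_{a,b}\boxtimes Y_{a',b'}$. By Proposition~\ref{PropCoh}, each $\HH^j(G,\bN^{(1)}\otimes\bN)$ is in the relevant multidegree a direct sum of functors
$$\Phi=\bigotimes_{l=1}^{p-1}\Sym^{n_l}(A\otimes B)\otimes\Sym^u(A\otimes B'^{(1)})\otimes\Sym^v(A'^{(1)}\otimes B).$$
With $n=\sum n_l$, we have $(a,b)=(n+u,n+v)$ and $(a',b')=(pv,pu)$. A Frobenius twist is the Brauer quotient of a $p$-th tensor power at $\CG_p$. Therefore $\Phi=(\sT[R])_W$, with $R=\CG_p^v\times\CG_p^u<\SG_{a'}\times\SG_{b'}$ and $W=\prod_l\SG_{n_l}\times\SG_u\times\SG_v$. Hence $\Phi\langle Y\rangle=(Y[R])_W$.

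Let $Q<W$ be a $p$-subgroup, and write $w_n,w_u,w_v$ for the values of $w$ on its three permutation sets. By \eqref{eqw} and \eqref{eqdeg}, the cohomology of $Y[R][Q]=Y[R\rtimes Q]$ lies in degree
$$-s\bigl((w_n+w_u)-(w_n+w_v)+(v+w_v)-(u+w_u)\bigr)=s(a-b).$$
By Lemma~\ref{LemBouc}, the same holds for $\Phi\langle Y\rangle$. Finally, there is a spectral sequence with
$$E_2^{i,j}=\HH^i\bigl(\HH^j(G,\bN^{(1)}\otimes\bN)\langle Y\rangle\bigr)\;\Rightarrow\;\HH^{i+j}(G,\nabla_{a,b}^{(1)}\otimes\nabla_{a',b'}).$$
Its non-zero terms have $i=s(a-b)$ and $j\ge0$.
\end{proof}

\section{New tensor categories}\label{SecNew}

\subsection{A limit of derived categories}

\subsubsection{}\label{Ultra} Fix a non-principal ultrafilter on the positive integers, to which `almost all $N$' will refer. Consider the ultraproduct of the categories $D^b(\Rep\,\GL_N)$. Its objects are sequences $Z=(Z_N)$, its morphism spaces are the ultraproducts of the morphism spaces, and a triangle is distinguished if it is so for almost all $N$. This is an idempotent complete rigid symmetric monoidal triangulated category. Since $\mk$ is finite, $\End(\unit)=\mk$.

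Evaluation at $(V,V^\ast)$ maps each $D^b(\cP_{a,b})$ to the ultraproduct. Let $\bD_m$ be the thick subcategory generated by the images for $a+b\le m$. Put $\bD_{-1}=0$ and $\bD=\bigcup_m\bD_m$. Then $\bD_m$ is closed under duality, $\bD_m\otimes\bD_{m'}\subset\bD_{m+m'}$ and $\bD_m^{(1)}\subset\bD_{pm}$. The centres of the groups $\GL_N$ give a $\mZ$-grading on $\bD$, in which $\cP_{a,b}$ has {\bf degree} $a-b$.

\begin{lemma}\label{LemRecoll}
The inclusion $\bD_{m-1}\subset\bD_m$ has both adjoints, and evaluation induces an equivalence
$$\bigoplus_{a+b=m}D^b(\cP_{a,b})\;\xrightarrow{\sim}\;\bD_m/\bD_{m-1}.$$
The left and right adjoints $j_!,j_\ast$ of the quotient functor satisfy $j_!\Gamma_Y\simeq\Delta_Y$ and $j_\ast S_Y\simeq\nabla_Y$, for all $Y\in K^b(\cY_{a,b})$ with $a+b=m$.
\end{lemma}
\begin{proof}
Call $a+b$ the level of $Y\in K^b(\cY_{a,b})$. As $\cP_{a,b}$ has finite global dimension, $\bD_m$ is generated by the $S_Y$ of level at most $m$, and also by the $\Gamma_Y$.

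Let $Y$ be a permutation module on a Young subgroup, of level $m$. The Koszul complex in \ref{Koszul} resolves $\nabla_Y$ by $S_Y$ and by modules $S_{Y'}$ of lower level, with the $Y'$ independent of $N$. So the cone of $S_Y\to\nabla_Y$ lies in $\bD_{m-1}$, and this extends to all $Y$ of level $m$. By duality the same holds for $\Delta_Y\to\Gamma_Y$. Inductively, $\bD_m$ is generated by the $\nabla_Y$ of level at most $m$, and also by the $\Delta_Y$.

For $Y$ of level $m$, Corollary~\ref{CorCoh}(i) now gives
\begin{equation}\label{eqOrth}
\Hom(\Delta_Y,\bD_{m-1})=0=\Hom(\bD_{m-1},\nabla_Y).
\end{equation}
So $\bD_m$ is generated by $\bD_{m-1}$ and its left orthogonal, and also by $\bD_{m-1}$ and its right orthogonal. This gives the adjoints and the stated values of $j_!$ and $j_\ast$.

In the quotient, morphisms $\Gamma_Y\to S_{Y'}[i]$ are the morphisms $\Delta_Y\to\nabla_{Y'}[i]$ in $\bD$. By Corollary~\ref{CorCoh}(i), evaluation is bijective on them. Both the $\Gamma_Y$ and the $S_{Y'}$ generate the source, so the functor is fully faithful. Its image is idempotent complete and contains generators, so it is an equivalence.
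\end{proof}

\subsubsection{}\label{Uniform} For $Z,Z'\in\bD$, the graded space $\bigoplus_i\Hom(Z_N,Z'_N[i])$ has dimension and range of degrees bounded independently of $N$, for almost all $N$. Indeed, this holds for $(\Delta_Y,\nabla_{Y'})$ by Corollary~\ref{CorCoh}(i), and it passes to cones and summands. In particular, this graded space equals $\bigoplus_i\Hom(Z,Z'[i])$ for almost all $N$.

\subsection{Perverse t-structures}
The {\bf closure} of a class of objects is the smallest class which contains it and is closed under extensions and direct summands.

\begin{lemma}\label{LemTilt}
For $Y=Y_{a,b}$, the complex $\Gamma_Y$ is a tilting complex in $D^b(\cP_{a,b})$. The associated t-structure is bounded, and its heart has finite length, with projective generator $\Gamma_Y$ and injective cogenerator $S_Y$. Moreover, $D^{\le0}$ is the closure of $\{\Gamma_Y[i]\,|\,i\ge0\}$ and $D^{\ge0}$ is the closure of $\{S_Y[i]\,|\,i\le0\}$.
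\end{lemma}
\begin{proof}
All Brauer quotients of $Y^\ast\otimes Y$ have cohomology in degree $0$. By Lemma~\ref{LemBouc} and \eqref{eqHom}, we have $\Hom(\Gamma_Y,\Gamma_Y[i])=0$ for $i\ne0$.

The Euler characteristic of $\Theta=\Theta_a\boxtimes\Theta_b^\ast$ is invertible in $\mk$. So any $Y'\in\cY_{a,b}$ is a summand of $\Theta\otimes(\Theta^\ast\otimes Y')$, which lies in the thick subcategory generated by $Y=\Theta\otimes M_{a,b}$. Hence $\Gamma_Y$ is a tilting complex.

By \cite{Ri}, $D^b(\cP_{a,b})$ is equivalent to the bounded derived category of the finite dimensional algebra $\End(\Gamma_Y)$, with $\Gamma_Y$ corresponding to the regular module. This algebra again has finite global dimension. We transport its standard t-structure. The remaining claims follow from $\Hom(-,S_Y)\simeq\Hom(\Gamma_Y,-)^\ast$.
\end{proof}

\begin{thm}\label{ThmHeart}
There is a bounded t-structure on $\bD$ with
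\begin{align*}
\bD^{\le0}&=\{Z\;|\;\Hom(Z,\nabla_{a,b}[i])=0\mbox{ for all $a,b$ and all }i<0\},\\
\bD^{\ge0}&=\{Z\;|\;\Hom(\Delta_{a,b},Z[i])=0\mbox{ for all $a,b$ and all }i<0\}.
\end{align*}
These are the closures of $\{\Delta_{a,b}[i]\,|\,i\ge0\}$ and of $\{\nabla_{a,b}[i]\,|\,i\le0\}$, respectively. The t-structure restricts to each $\bD_m$. Its heart $\bG_s$, with the tensor product of $\bD$, is a pretannakian category which contains $V$.
\end{thm}
\begin{proof}
Lemma~\ref{LemRecoll} provides a recollement of $\bD_m$, with inclusion $i_\ast:\bD_{m-1}\to\bD_m$ and quotient functor $j^\ast$. By induction on $m$, we glue the t-structure of $\bD_{m-1}$ with those in Lemma~\ref{LemTilt}, see \cite[\S1.4]{BBD}. Thus $Z\in\bD_m^{\le0}$ if and only if $j^\ast Z\in D^{\le0}$ and $i^\ast Z\in\bD_{m-1}^{\le0}$. Likewise, $Z\in\bD_m^{\ge0}$ if and only if $j^\ast Z\in D^{\ge0}$ and $i^!Z\in\bD_{m-1}^{\ge0}$.

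The descriptions by vanishing follow by adjunction; by \eqref{eqOrth}, the conditions with $a+b>m$ are automatic. The descriptions as closures follow from the triangles
$$j_!j^\ast Z\to Z\to i_\ast i^\ast Z\qquad\mbox{and}\qquad i_\ast i^!Z\to Z\to j_\ast j^\ast Z.$$
Gluing preserves boundedness and finite length of the heart, and $i_\ast$ is t-exact. So we obtain a bounded t-structure on $\bD$ whose heart has finite length.

Since $\Delta_{a,b}^\ast\simeq\nabla_{b,a}$, duality exchanges $\bD^{\le0}$ and $\bD^{\ge0}$. By Corollary~\ref{CorCoh}(ii), for $i<0$ we have
$$\Hom(\Delta_{a_1,b_1}\otimes\Delta_{a_2,b_2},\nabla_{a_3,b_3}[i])=\Hom(\unit,\nabla_{b_1,a_1}\otimes\nabla_{b_2,a_2}\otimes\nabla_{a_3,b_3}[i])=0.$$
Hence $\bD^{\le0}$ is closed under tensor products, and by duality so is $\bD^{\ge0}$. The heart is therefore closed under tensor products and duals. Its short exact sequences are distinguished triangles, so the tensor product is exact. Finally, $\unit=\Delta_{0,0}=\nabla_{0,0}$ and $V=\Delta_{1,0}=\nabla_{1,0}$ lie in the heart.
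\end{proof}

\section{Frobenius twists in the new categories}\label{SecFrob}

\subsection{The shifted Frobenius pullback}
Define an exact functor $F:\bD\to\bD$ by $F(Z)=Z^{(1)}[se]$, for $Z$ of degree $e$.

\begin{prop}\label{PropF}
The functor $F$ is t-exact.
\end{prop}
\begin{proof}
Corollary~\ref{CorCoh}(iii) states that $F(\nabla_{a,b})\in\bD^{\ge0}$. So $F$ preserves $\bD^{\ge0}$. As $F(Z^\ast)\simeq F(Z)^\ast$, it also preserves $\bD^{\le0}$.
\end{proof}

\begin{lemma}\label{LemPi}
For each $m$ there is $\Pi\in\bD_m$ such that, for all non-zero $Z\in\bG_s\cap\bD_m$, we have $\Hom(\Pi,Z[i])\ne0$ if and only if $i=0$.
\end{lemma}
\begin{proof}
In the ind-completion of $\bG_s\cap\bD_m$, let $I$ be the injective hull of the sum of the simple objects, one from each isomorphism class. Then $Z\mapsto\Hom(\HH^0Z,I)$ is a cohomological functor on $\bD_m$, whose values on the shifts of any object have finite total dimension.

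The category $\bD_m$ is idempotent complete and is Ext-finite by \ref{Uniform}. It has a strong generator, being glued from finitely many derived categories of algebras of finite global dimension. By \cite[Theorem~1.3]{BV}, on such a category every functor of this kind is representable. Take for $\Pi$ the dual of the representing object.
\end{proof}

\subsection{Tate cohomology of tensor powers}\label{SecTate}

\begin{prop}\label{PropTate}
Let $Z\in\bG_s\cap\bD_m$ have degree $e$, and let $\Pi\in\bD_{pm}$ be as in Lemma~\ref{LemPi}. For all $j\in\mZ$,
$$\dim\hH^j\bigl(\CG_p,\Hom(\Pi,Z^{\otimes p})\bigr)=\dim\Hom(\Pi,F(Z)).$$
\end{prop}
\begin{proof}
The objects $Z^{\otimes p}$ and $F(Z)$ lie in the heart. By \ref{Uniform}, for almost all $N$ the graded spaces $\Hom^\ast(\Pi_N,Z_N^{\otimes p})$ and $\Hom^\ast(\Pi_N,Z_N^{(1)})$ are concentrated in degrees $0$ and $se$, respectively. It suffices to prove the formula for such $N$, which we omit from the notation.

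Choose a finite saturated set of dominant weights whose Serre subcategory of $\Rep\,G$ contains the terms of the complexes $\Pi$ and $Z^{\otimes p}$. This subcategory has enough projectives, finite global dimension, and the same Ext groups as $\Rep\,G$, see \cite[II.A]{Ja}. We may thus assume that $\Pi$ is a bounded complex of its projective objects. Then $K=\Hom^\bullet(\Pi,Z^{\otimes p})$ is a bounded complex of $\mk\CG_p$-modules with cohomology in degree $0$. The left-hand side of the formula is the dimension of its Tate hypercohomology $\hH^j(\CG_p,K)$.

This is computed by a total complex with one copy of $\Hom(\Pi^{-u},(Z^{\otimes p})^v)$ for each Tate degree $t\in\mZ$, in total degree $u+v+t$. Give this component the weight $pu+v$. The Tate differential has weight $0$, the differential of $Z^{\otimes p}$ has weight $1$, and that of $\Pi$ has weight $p$. Consider the spectral sequence of the finite filtration by weight.

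The group $\CG_p$ freely permutes the summands $Z^{i_1}\otimes\cdots\otimes Z^{i_p}$ whose indices are not all equal, and $\hH^t(\CG_p,(Z^i)^{\otimes p})=(Z^i)^{(1)}$ for all $t$. So the first page has one copy of $\Hom(\Pi^{-u},(Z^i)^{(1)})$ for each $t$, in weight $p(u+i)$. The first possible differential is therefore $d_p$. It is the sum of the differential of $\Pi$ and a map induced by
$$d':(Z^i)^{(1)}\to(Z^{i+1})^{(1)},$$
the differential $d_p$ in the analogous spectral sequence for $Z^{\otimes p}$ alone.

We claim that $d'$ is a non-zero multiple of the twisted differential of $Z$. The map $d'$ is natural in the complex of vector spaces $Z$. Every $x\in Z^i$ is the image of the generator under a chain map from the complex $\mk\xrightarrow{\sim}\mk$ in degrees $i,i+1$. For that complex the $p$-th tensor power is acyclic, so $d'$ must be a non-zero scalar $c$, depending only on $i$ and $t$. By naturality, $d'(x^{(1)})=c\,(dx)^{(1)}$, as claimed.

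The differential $d_p$ preserves $r=t+(p-1)i$. After rescaling, the $p$-th page is thus the direct sum over $r\in\mZ$ of the complexes $\Hom^\bullet(\Pi,Z^{(1)})[-r]$. The next page is concentrated in the single weight $pse$, and has one copy of $\Hom(\Pi,Z^{(1)}[se])$ in each total degree. The spectral sequence degenerates there.
\end{proof}

\begin{thm}\label{ThmExist}
For each $s\in\mZ$, the category $\bG_s$ is locally semisimple and $V\in\bG_s$ is pure of type $s$. The same holds after extension of scalars from $\mF_p$ to any field.
\end{thm}
\begin{proof}
We verify \ref{LSS}(b). Consider a short exact sequence
$$0\to\unit\xrightarrow{\alpha}Z\to Z'\to0$$
in $\bG_s\cap\bD_m$. We may assume that $Z$ has degree $0$. Take $\Pi\in\bD_{pm}$ as in Lemma~\ref{LemPi} and put $\tau(U)=\hH^{-1}(\CG_p,\Hom(\Pi,U^{\otimes p}))$.

The object $Z^{\otimes p}$ has a $\CG_p$-stable filtration with bottom term $\unit$, top term $Z'^{\otimes p}$, and all other terms induced from the trivial group. Hence $\tau(\unit)\to\tau(Z)\to\tau(Z')$ is exact in the middle. By Propositions~\ref{PropF} and~\ref{PropTate}, we have $\dim\tau(Z)=\dim\tau(\unit)+\dim\tau(Z')$. So $\tau(\unit)\to\tau(Z)$ is injective.

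Now $\tau(\unit)=\Hom(\Pi,\unit)\ne0$, and $\hH^{-1}$ is a subspace of the coinvariants. Therefore $\alpha^{\otimes p}$ has non-zero image in $(Z^{\otimes p})_{\CG_p}$. The transfer $\Sym^pZ\to(Z^{\otimes p})_{\CG_p}$ sends $\alpha^p$ to $(p-1)!$ times this image, so $\alpha^p\ne0$.

Next we find the type of $V$. The part of $\bD_p$ of degree $p$ is $D^b(\cP_{p,0})$. By Lemma~\ref{LemTilt}, its heart has projective generator $\Gamma_Y$, with $Y=Y_{p,0}$. By \ref{Principle}, the $\SG_p$-module $\Hom(\Gamma_Y,V^{\otimes p})$ is $\HH^0(Y^\ast)$, which is quasi-isomorphic to $Y^\ast$. By Lemma~\ref{LemTheta}, it is stably a sum of copies of $\mk[-s]=\Omega^s\mk$. It follows that
$$\Hom(\Gamma_Y,\Fr_MV)=\Triv_{\SG_p}\bigl(M^\ast\otimes\HH^0(Y^\ast)\bigr)$$
vanishes for $M\not\simeq\Omega^s\mk$. So $V$ is pure of type $s$.

Finally, let $K/\mF_p$ be a field extension. Extension of scalars gives a pretannakian category over $K$, see \cite[\S5]{De3}. The tensor functor $U\mapsto U_K$ extends scalars on morphism spaces, and every object embeds in some $U_K$. In particular $V_K$ is pure of type $s$. A non-zero morphism $\alpha:\unit\to U_K$ factors through $(U_0)_K$, where $U_0\subset U$ is the maximal subobject which is a sum of copies of $\unit$. If $\cA$ is as in \ref{LSS}(a) for $\bG_s$, then $\cA_K\otimes\alpha$ is a split monomorphism. Hence $\alpha^p\ne0$, and \ref{LSS}(b) holds over $K$.
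\end{proof}

\subsection{Consequences}\label{SecCons}

\begin{proof}[Proof of Theorem~\ref{ThmD}]
By \eqref{eqOs}, the only pure simple objects of $\Ver_p$ are $J_1$ and $J_{p-1}$. So $\Ver_p$ has no non-zero pure object of type $s\notin\{0,p-1\}$. The functors $\Fr_M$ commute with $\cA\otimes-$, so a local direct summand of a pure object is pure of the same type. This proves (i).

By Theorem~\ref{ThmA}, extending scalars if necessary, no locally semisimple category of moderate growth has a non-zero pure object of type $s$. Purity is the vanishing of finitely many objects $\Fr_M(X)$, so the same is true for an ultraproduct of such categories. Tensor functors are faithful and preserve types, which proves (ii).

For (iii), let $p>3$ and let $X\ne0$ have type $2$. Then $\Fin(X)\ne0$, whereas $\Fr_\pm(X)=0$. If $p=3$ and $X\ne0$ has type $1$, then $\Fin(X)=0$, whereas $\Fin(X\otimes X^\ast)\ne0$. Finally, by Theorem~\ref{ThmPure}, $\Fr_+(X)$ always has type $0$ and $\Fr_-(X)$ always has type $p-1$.
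\end{proof}

\begin{rem}
The difficulty in Theorem~\ref{ThmC} lies in local semisimplicity. In $\Ver_{p^2}$ there is a monomorphism $\unit\to P$ with $\Fr(P)=0$, see \cite[\S4.9]{BEO}. The filtration of $P^{\otimes p}$ then shows that $P/\unit$ is pure of type $-1$. In that example, however, it is the failure of exactness of $\Fr$ which produces the new type.
\end{rem}

We have not been able to decide whether the new types can occur in a semisimple category.

\begin{qu}
Does $\bG_s$ admit a tensor functor to a semisimple tensor category when $s$ is not divisible by $p-1$?
\end{qu}

\end{document}
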